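\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{span}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\EE}{\mathbf E}
\newcommand{\scrF}{\mathscr F}
\newcommand{\calC}{\mathcal C}

\begin{document}

\title{Ideals in the group algebras of lattices of affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice of an irreducible affine building of dimension at least $2$, possibly exotic, and let $k$ be a field of characteristic zero. We prove that every non-zero two-sided ideal of $k\Gamma$ has finite codimension. The assumption on the characteristic cannot be removed.
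\end{abstract}

\tableofcontents

\section*{Introduction}

Margulis' Normal Subgroup Theorem \cite{Margulis} says that a lattice in a simple adjoint group of higher rank over a local field has no infinite proper quotient. When the field is non-archimedean, such a lattice acts on a Bruhat--Tits building. In dimension $2$ there are other affine buildings, called \emph{exotic}, whose lattices come with no ambient algebraic group. Bader, Furman and L\'ecureux \cite{BFL} proved the Normal Subgroup Theorem for all cocompact lattices of $\tilde A_2$-buildings, and L\'ecureux and Witzel \cite{LW} extended it to all irreducible types in dimension $2$.

These theorems describe what happens when one imposes a relation $\gamma=1$ on the group. We are concerned with an arbitrary linear relation $\sum c_\gamma\gamma=0$. This is a more demanding question. For instance, the first Grigorchuk group has no infinite proper quotient, but its complex group algebra has proper quotients of infinite dimension \cite{GMR}.

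In the whole paper, $X$ is a thick, locally finite, irreducible affine building of dimension at least $2$. A \emph{lattice} of $X$ is a subgroup $\Gamma<\Aut(X)$ with finite vertex stabilizers such that $\sum 1/|\Gamma_x|<\infty$, where $x$ ranges over representatives of the orbits of vertices. It need not be cocompact.

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice of $X$ and let $k$ be a field of characteristic zero. Then every non-zero two-sided ideal of $k\Gamma$ has finite codimension.
\end{theorem}

Applied to the kernel of $k\Gamma\to k[\Gamma/N]$, this gives back the Normal Subgroup Theorem, which we do not use. For some exotic lattices we obtain a list of all ideals.

\begin{corollary}\label{cor}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item If $\Gamma$ is a cocompact lattice of an exotic $\tilde A_2$-building, then every non-zero ideal of $k\Gamma$ is the preimage of an ideal of $k[\Gamma/N]$, for some normal subgroup $N$ of finite index.
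\item If $\Gamma$ is a simple lattice of $X$, then the only ideals of $k\Gamma$ are $0$, the augmentation ideal and $k\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $I\neq0$ is an ideal, then $\Gamma$ acts on the finite-dimensional space $k\Gamma/I$. In the first case, every finite-dimensional representation of $\Gamma$ has finite image, by the main theorem of \cite{BCL}. In the second case it is trivial, because $\Gamma$ is infinite and finitely generated (Corollary \ref{fg}) and finitely generated linear groups are residually finite. Finally, $I$ contains $\gamma-1$ for every $\gamma$ in the kernel.
\end{proof}

Simple cocompact lattices exist in type $\tilde C_2$, by \cite{TW} and \cite{LW}. The problem of finding groups whose group algebra has only three ideals goes back to Kaplansky; see \cite{BHPS} for examples.

In fact we prove a one-sided statement, in which the relation is allowed to vary from point to point.

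\begin{theorem}\label{onesided}
Let $\Gamma$ and $k$ be as in Theorem \ref{main}. Let $e$ be a vector in a $k\Gamma$-module such that $k\Gamma e$ is infinite-dimensional. Then for every finite set $T\subset\Gamma$ there is $\sigma\in\Gamma$ such that the vectors $\gamma\sigma e$, $\gamma\in T$, are linearly independent.
\end{theorem}

Theorem \ref{main} is the case where $e=1\in k\Gamma/I$ and $T$ is the support of a non-zero element of $I$. For permutation modules, Theorem \ref{onesided} says that confined subgroups of $\Gamma$ have finite index; see \cite{BGL} for that statement in Lie groups.

Over every field of positive characteristic, Theorem \ref{main} fails for some arithmetic $\tilde A_2$-lattice (Example \ref{charp}). It remains true if the characteristic is large in terms of the support of the relation, with a uniform bound on the codimension (Theorem \ref{uniform}). We do not know whether it holds over all fields when $X$ is exotic.

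\medskip

The proof keeps Margulis' division into an amenability half and a property (T) half. A module need not carry any invariant inner product, so we replace unit vectors by \emph{filtrations}, which are weighted flags of finite-dimensional subspaces. We prove that a module satisfying a relation has almost invariant filtrations (Theorem \ref{amenable}), and that a module with almost invariant filtrations has a finite-dimensional submodule (Theorem \ref{linearT}). In both halves, inner products are supplied locally by the Kempf--Ness theorem.

For the first half, the Factor Theorem of \cite{BFL,LW} is replaced by a rank estimate. Seen from far away along a wall, distinct translates of a chamber at infinity become nearly adjacent, and each pair of them spreads over a whole panel. Unless the module is amenable, this makes the corresponding vectors nearly orthogonal, which a relation forbids. The idea of moving along walls is taken from \cite{Margulis,BCL,BFL}. The rank estimate is modelled on the bounds for design matrices in \cite{BDWY}, combined with Forster's isotropic position \cite{Forster}.

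The second half is Garland's method, in the form given by angle criteria \cite{Kassabov,Oppenheim}, and with non-linear targets as in \cite{IN}. For unitary representations, the expansion of subspaces was deduced from property (T) by Lubotzky and Zelmanov \cite{LZ}, who raised the question of non-unitary ones.

\medskip
\textbf{Structure of the paper.} Section 1 contains the linear algebra and does not involve buildings. Section 2 introduces the measures that we use, and Section 3 proves the equidistribution along walls. The property (T) half is in Section 4. In Section 5 we prove the amenability half, conclude, and discuss positive characteristic.

\section{Filtrations and their barycenters}

In this section $M$ is a complex vector space.

\subsection{The space of filtrations}

A \emph{filtration} is a family $f=(f_t)_{t>0}$ of the form $f_t=\Span\{e_i\mid a_i\geq t\}$, where the $e_i\in M$ are finitely many independent vectors and the \emph{weights} $a_i$ are non-negative. Let $\calC(M)$ be the set of filtrations. Any two flags are split by a common basis. Hence two filtrations $f,f'$ can be written with the same vectors $e_i$, and weights $a_i$, $a_i'$. We put
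\[
\langle f,f'\rangle=\iint\dim(f_t\cap f'_{t'})\,dt\,dt'=\sum a_ia_i',\qquad \|f\|^2=\langle f,f\rangle,\qquad d(f,f')^2=\sum(a_i-a_i')^2 .
\]
We write $\sqrt f$ for the filtration with weights $\sqrt{a_i}$.

Let $h$ be a Hermitian inner product on a finite-dimensional subspace containing $f$ and $f'$. Denote by $P_U$ the orthogonal projection on $U$, and set $f^h=\int_0^\infty P_{f_t}\,dt$. Then $\|f^h\|_2=\|f\|$ for the Hilbert--Schmidt norm. Moreover $\tr(f^hf'^h)\geq\langle f,f'\rangle$, with equality if the $e_i$ are orthogonal. Thus
\begin{equation}\label{maxh}
d(f,f')=\max_h\|f^h-f'^h\|_2 ,
\end{equation}
and in particular $d$ is a metric.

Suppose that a countable group $\Gamma$ acts linearly on $M$. We say that $M$ has \emph{almost invariant filtrations} if there are $f_n\in\calC(M)$ with $\|f_n\|=1$ and $d(\gamma f_n,f_n)\to0$ for all $\gamma\in\Gamma$.

\begin{lemma}\label{cauchy}
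Let $(f_n)$ be a Cauchy sequence in $\calC(M)$ with $\lim\|f_n\|>0$ and $d(\gamma f_n,f_n)\to0$ for all $\gamma$. Then $M$ has a non-zero finite-dimensional submodule.
\end{lemma}

\begin{proof}
The weights of $f_n$, in decreasing order, converge in $\ell^2$ to a non-zero sequence. Choose $t>0$ below its largest term and different from all its terms. There is $\varepsilon>0$ such that, for large $n$, no weight of $f_n$ is within $\varepsilon$ of $t$. If two filtrations with this property are at distance less than $2\varepsilon$, a common basis shows that their subspaces of index $t$ are equal. So $(f_n)_t$ is eventually a fixed non-zero subspace, and this subspace is invariant.
\end{proof}

\subsection{Barycenters}

The next two statements are forms of the Kempf--Ness theorem and of the Harder--Narasimhan filtration (see \cite{KN,Totaro}). We include the proofs because their notation is needed later.

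\begin{lemma}\label{balanced}
Let $U_j$ be finitely many subspaces of a finite-dimensional space $V$, let $m_j>0$, and put $\deg U=\sum m_j\dim(U_j\cap U)$. Assume that $\deg V=t\dim V$ and that $\deg U<t\dim U$ for every proper non-zero $U$. Then there is an inner product on $V$ for which $\sum m_jP_{U_j}=t\,\mathrm{Id}$.
\end{lemma}

\begin{proof}
Fix a reference inner product and consider the function
\[
\Phi(h)=\sum m_j\log\det(h|_{U_j})-t\log\det h ,
\]
which is invariant under scaling. Let $H$ be Hermitian and non-scalar, with eigenvalues $\lambda_1\leq\dots\leq\lambda_n$, and let $F_i$ be spanned by the first $i$ eigenvectors. By the Cauchy--Binet formula, $\tau\mapsto\Phi(e^{\tau H})$ is convex, and its slope at $+\infty$ is $\sum_{i<n}(\lambda_{i+1}-\lambda_i)(ti-\deg F_i)>0$. Hence $\Phi$ is proper modulo scalars and has a minimum. The vanishing of its differential there is the required identity.
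\end{proof}

\begin{proposition}\label{bar}
Let $\mu$ be a finitely supported probability measure on $\calC(M)$. There is a unique filtration $b=b(\mu)$ such that, for all $g\in\calC(M)$,
\begin{align}
\int\langle f,g\rangle\,d\mu(f)&\leq\langle b,g\rangle,\quad\text{with equality for }g=b,\label{jensen}\\
\int d(f,g)^2d\mu(f)&\geq\int d(f,b)^2d\mu(f)+d(b,g)^2.\label{variance}
\end{align}
Moreover, there are inner products $h$ for which $\|\int f^hd\mu(f)-b^h\|_2$ is arbitrarily small.
\end{proposition}

\begin{proof}
Let $V$ be the span of all the subspaces $f_t$, for $f$ in the support of $\mu$, and put $\deg U=\iint\dim(f_t\cap U)\,dt\,d\mu(f)$. This function has the form considered in Lemma \ref{balanced}, and $\deg(U+U')+\deg(U\cap U')\geq\deg U+\deg U'$.

Define $0=V_0\subsetneq\dots\subsetneq V_n=V$ inductively, by taking $V_i$ of minimal dimension among the subspaces of $V$ which maximize the slope
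\[
t_i=\frac{\deg V_i-\deg V_{i-1}}{\dim V_i-\dim V_{i-1}} .
\]
Then $t_1\geq\dots\geq t_n>0$. Let $b$ be the filtration split by this flag which has weight $t_i$ on $V_i/V_{i-1}$. For a subspace $U$, put $\gr_iU=(U\cap V_i)/(U\cap V_{i-1})\subset V_i/V_{i-1}$. We have
\begin{equation}\label{slope}
\deg(U\cap V_i)-\deg(U\cap V_{i-1})\leq\deg\big((U\cap V_i)+V_{i-1}\big)-\deg V_{i-1}\leq t_i\dim\gr_iU .
\end{equation}
Summing over $i$ gives $\deg U\leq\int\dim(b_t\cap U)\,dt$, with equality for $U=V_i$. Taking $U=g_{t'}$ and integrating gives \eqref{jensen}. Expanding the squares, we deduce \eqref{variance}, which implies uniqueness.

By the minimality of $V_i$, Lemma \ref{balanced} applies to the subspaces $\gr_if_t$ of $V_i/V_{i-1}$. It gives an inner product $h_i$ for which
\begin{equation}\label{isotropic}
\iint P_{\gr_if_t}\,dt\,d\mu(f)=t_i\,\mathrm{Id}.
\end{equation}
Choose a splitting $V=\bigoplus V_i/V_{i-1}$. As $R\to\infty$, the map $\bigoplus R^i\,\mathrm{Id}$ preserves the flag and moves any $U\subset V$ towards $\bigoplus\gr_iU$. So $h=\bigoplus R^{2i}h_i$ satisfies the last assertion for large $R$.
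\end{proof}

Note that $\|b(\mu)\|\leq\int\|f\|\,d\mu(f)$, by \eqref{jensen}.

\subsection{Two applications}

We regard a line of $M$ as a filtration with a single weight, equal to $1$.

\begin{lemma}\label{lines}
Let $\mu$ be a finitely supported probability measure on lines, and $b=b(\mu)$. Then $\|\sqrt b\|=1$. Moreover, there are a Hilbert space $\mathcal H$ and a map $e\mapsto\bar e$ from $M\setminus\{0\}$ to its unit sphere, with the following properties.
\begin{enumerate}
\item The map does not increase the rank of any family of vectors.
\item If $\mu'$ is another such measure, $b'=b(\mu')$ and $K>0$, there is an orthogonal projection $Z$ of $\mathcal H$ such that
\[
\int\|Z\bar e\|^2d\mu(\CC e)\leq\frac1K,\qquad\int\|Z\bar e\|^2d\mu'(\CC e)\geq1-\sqrt K\,\langle\sqrt b,\sqrt{b'}\rangle .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Keep the notation of the last proof. The sum of the weights of $b$ is $\deg V=1$. Put $V_{n+1}=M$ and $t_{n+1}=0$, and let $h_{n+1}$ be any inner product on $M/V$. Let $\mathcal H$ be the completion of $\bigoplus_{i\leq n+1}(V_i/V_{i-1},h_i)$. If $e\in V_i\setminus V_{i-1}$, let $\bar e$ be its normalized image in $V_i/V_{i-1}$, and put $t(e)=t_i$. If $e\in U$ then $\bar e\in\bigoplus\gr_iU$, which proves (1).

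Define $t'(e)$ in the same way from $\mu'$. Let $Z$ be the projection on the closure of $M/V\oplus\bigoplus_{i\leq n}\gr_i(b'_{Kt_i})$, and let $a_l,a'_l$ be the weights of $b,b'$ in a common basis. By \eqref{isotropic},
\[
\int\|Z\bar e\|^2d\mu=\sum_{i\leq n}t_i\dim\gr_i(b'_{Kt_i})=\sum_{a'_l\geq Ka_l}a_l\leq\frac1K .
\]
We have $Z\bar e=\bar e$ whenever $t'(e)\geq Kt(e)$. To bound the $\mu'$-measure of the other lines, apply \eqref{slope} for $\mu'$ to $U=b_{t'_i/K}$, and sum over $i$. This measure is at most
\[
\sum_{a_l\geq a'_l/K}a'_l\leq\sqrt K\sum_l\sqrt{a_la'_l}.\qedhere
\]
\end{proof}

From now on we fix a non-principal ultrafilter $\omega$ on the positive integers.

\begin{lemma}\label{average}
Let $f_n\in\calC(M)$ have norm $1$, and put $\rho(\gamma)=\lim_\omega\langle\gamma f_n,f_n\rangle$. Assume that there is $c>0$ such that, for every finitely supported probability measure $p$ on $\Gamma$, some $a\in\Gamma$ satisfies $\sum_\gamma p(\gamma)\rho(a\gamma)\geq c$. Then $M$ has almost invariant filtrations.
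\end{lemma}

\begin{proof}
Let $g_n^p=b(\sum p(\gamma)\delta_{\gamma f_n})$ and $r=\inf_p\lim_\omega\|g^p_n\|$. By \eqref{jensen} we have $\|g^p_n\|\geq\langle ag^p_n,f_n\rangle\geq\sum p(\gamma)\langle a\gamma f_n,f_n\rangle$, so $r\geq c$. Choose $p$ with $\lim_\omega\|g_n^p\|^2\leq r^2+\varepsilon$. Given $\gamma$, put $g=g^p_n$ and $g'=g_n^{(p+\gamma p)/2}$. Again by \eqref{jensen}, $2\|g'\|^2\leq\langle g,g'\rangle+\langle\gamma g,g'\rangle$, that is,
\[
d(g,g')^2+d(\gamma g,g')^2\leq2\big(\|g\|^2-\|g'\|^2\big).
\]
Hence $\lim_\omega d(g^p_n,\gamma g^p_n)^2\leq4\varepsilon$ for every $\gamma$. It remains to rescale the weights and let $\varepsilon\to0$.
\end{proof}

\section{Affine buildings}

We refer to \cite{AB} for standard facts about buildings. Until the end of \S\ref{sec:amenable}, $\Gamma$ is a type-preserving lattice of $X$.

\subsection{Generalities}

We use the complete system of apartments. Let $\Sigma$ be the model apartment, with origin at a special vertex, whose type we call $0$. Its Weyl group is $W=W_0\ltimes L$, where $L$ is the group of translations, identified with the set of vertices of type $0$ in $\Sigma$. Let $c_0$ be an alcove at the origin, $Q$ the closed sector containing it, $S$ the set of simple reflections of $W_0$, and $w_0$ the longest element. The diagram of $(W_0,S)$ is connected and has at least two vertices.

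The building is regular \cite{ParkinsonHecke}. Thus a panel in the image of a wall $H$ of $\Sigma$ lies in $q_H+1$ alcoves, where $q_H\geq2$ depends only on the $W$-orbit of $H$.

A \emph{convex set} $Y\subset\Sigma$ is an intersection of closed half-apartments which contains an alcove. A wall \emph{crosses} $Y$ if it separates two of its alcoves. An \emph{embedding} is a type-preserving isometric map to $X$. Let $c\not\subset Y$ be an alcove adjacent to an alcove of $Y$ along a wall $H$. Then $H$ is the only wall which crosses $\Conv(Y\cup c)$ and not $Y$. Each of the $q_H$ possible images of $c$ extends a given embedding of $Y$, in a unique way, to $\Conv(Y\cup c)$. This follows from the gate property and the extension of isometries \cite[Theorem 5.73]{AB}.

Let $\Delta$ be the compact space of chambers at infinity, with Weyl distance $\delta$. For a vertex $x$ of type $0$ and $\xi\in\Delta$, let $\phi_{x,\xi}\colon Q\to X$ be the embedding onto the sector from $x$ to $\xi$. The alcove $\phi_{x,\xi}(c_0)$ is the \emph{germ} of $\xi$ at $x$. We also write $\phi(wQ)$ for the chamber at infinity defined by this sector.

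An automorphism which fixes every chamber at infinity is trivial. Indeed, it stabilizes every apartment, hence by thickness every alcove, hence every panel.

\subsection{The Cartan flow and harmonic measures}

The \emph{Cartan flow} $\scrF$ is the space of embeddings $\phi\colon\Sigma\to X$. As in \cite{BFL}, it carries a natural measure $m$. For a finite convex set $Y$, the \emph{cylinder} of all $\phi$ extending a given embedding of $Y$ has mass $\prod q_H^{-1}$, the product being over the walls crossing $Y$. This measure is invariant under $\Gamma\times W$. Conditionally on $\phi|_Y$, the restriction of $\phi$ to a larger convex set is obtained by one uniform choice for each new wall.

Let $\nu_x$ be the law of $\phi(Q)$ given $\phi(0)=x$. These measures have full support and are mutually equivalent, with continuous positive densities \cite[Theorem 3.17]{Parkinson}. Fix a vertex $o$ of type $0$ and put $\nu=\nu_o$. For $s\in S$, let $E_s$ be the conditional expectation, for $\nu$, with respect to the $s$-panel of a chamber.

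Let $\lambda\in L$ lie in the relative interior of the face $Q\cap sQ$. The only walls parallel to $\lambda$ are those parallel to that face. The $s$-panel of $\xi$ determines the ray $\phi_{x,\xi}(\RR_+\lambda)$, and conversely. Counting walls gives the following three facts.
\begin{itemize}
\item[(M1)] The map $\phi\mapsto(\phi(Q),\phi(-Q))$ identifies $\{\phi(0)=x\}$ with the set of pairs of chambers whose germs at $x$ are opposite. It sends $m$ to a multiple of the restriction of $\nu_x\times\nu_x$.
\item[(M2)] The conditional measure of $\nu_x$ on an $s$-panel is obtained by choosing the germ uniformly among the alcoves containing the initial segment of the ray, and then making one uniform choice for each wall parallel to $\lambda$ which crosses $Q$. It has no atoms.
\item[(M3)] If $Y\supset c_0$ is finite and convex, then $\phi|_{\RR_+\lambda}$ has finitely many extensions to $\Conv(Y+\RR_+\lambda)$, and they are equally likely given $\phi|_{\RR_+\lambda}$.
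\end{itemize}
For (M3), note that only finitely many walls cross this set without crossing $\Conv(c_0\cup\RR_+\lambda)$.

Choose representatives of the $\Gamma$-orbits of vertices. Put $\chi(x)=1/|\Gamma_x|$ for these, and $\chi=0$ elsewhere, so that $\sum_{a\in\Gamma}\chi(ax)=1$ for all $x$. The number $v=\int\chi(\phi(0))\,dm$ is finite. Integration of $\Gamma$-invariant functions against $\hat m=v^{-1}\chi(\phi(0))\,m$ defines the $W$-invariant probability measure of $\Gamma\backslash\scrF$. Let $\nu'$ be the law of $\phi(Q)$ under $\hat m$. It is equivalent to $\nu$.

\subsection{Random galleries}

Fix a reduced word $s_1\cdots s_n$ for $w_0$. The \emph{random gallery} of this type starts from $\xi_0$ with law $\nu$, and chooses $\xi_j$ in the $s_j$-panel of $\xi_{j-1}$ according to the conditional measure. Each $\xi_j$ has law $\nu$.

Let $\xi'$ be a chamber depending only on $\xi_0$. By (M2), $\xi_j$ is almost surely not the projection of $\xi'$ on the panel in which it is chosen. Hence
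\begin{equation}\label{demazure}
\delta(\xi',\xi_j)=\delta(\xi',\xi_0)*s_1*\dots*s_j ,
\end{equation}
where $w*s$ is the longer of $w$ and $ws$. Recall that this (Demazure) product is associative and monotone for the Bruhat order. In particular, a given chamber is opposite to almost every chamber. With (M1), this shows that a subset of $\scrF$ is null if and only if its image in $\Delta\times\Delta$ is null.

\begin{lemma}\label{gallery}
The law of $(\xi_0,\xi_n)$ is equivalent to $\nu\times\nu$. In particular, the kernel of $E_{s_1}\cdots E_{s_n}$ has a density, and a function fixed by all the $E_s$ is constant.
\end{lemma}

\begin{proof}
The class of the law of the gallery does not change if we replace $o$ by another vertex $x$ of type $0$. Almost surely the gallery is minimal, so it lies in an apartment, and for some $x$ its consecutive germs at $x$ are distinct.

On this event, the law of the gallery based at $x$ is proportional to the law of $(\phi(w_jQ))_j$ given $\phi(0)=x$, where $w_j=s_1\cdots s_j$. Indeed, the walls added when we adjoin $w_jQ$ to the convex hull of the previous sectors are the wall between $w_{j-1}Q$ and $w_jQ$ and its parallels on the side of $w_jQ$. These give the choices described in (M2). We conclude by (M1), summing over $x$.
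\end{proof}

\begin{lemma}\label{separate}
Let $1\neq g\in\Gamma$, $s\in S$ and $s^*=w_0sw_0$. For $\nu\times\nu$-almost every $(\xi,\zeta)$, the projections of $\xi$ and $g\xi$ on the $s^*$-panel of $\zeta$ are distinct.
\end{lemma}

\begin{proof}
For $t\in S$ let $D_t=\{\xi\mid\delta(\xi,g\xi)\in W_{S\setminus t}\}$. We first show that these sets are null. By (M2), almost every point of a Borel set is $t$-adjacent to another point of that set.

Let $\xi\neq\xi'$ be $t$-adjacent chambers of $D_t$. Put $w=\delta(\xi,g\xi)$ and $w'=\delta(\xi',g\xi')$. Then $wt=\delta(\xi,g\xi')=tw'$. So $w$ lies in $W_{S\setminus t}\cap tW_{S\setminus t}t$, which is generated by the elements of $S\setminus t$ commuting with $t$ \cite[Lemma 2.25]{AB}. Therefore $D_t\subset D_{t'}$ up to a null set when $t$ and $t'$ do not commute. The diagram is connected, so every $D_t$ agrees almost everywhere with the set $D$ of chambers fixed by $g$.

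Given $t\in S$, choose $t'$ not commuting with $t$, and let $D'=\{E_t1_D>0\}$. Almost every $\xi\in D'$ is $t'$-adjacent to another $\xi'\in D'$. Then $\xi$ and $\xi'$ are the inner terms of a gallery of reduced type $tt't$ whose ends are in $D$. Such a gallery is determined by its ends, so $\xi\in D$. Thus $1_D$ is fixed by every $E_t$, and $D$ is null or conull. It is closed and $g\neq1$, so it is null.

Now take a random gallery with $s_n=s^*$. Then $s_1\cdots s_{n-1}=sw_0$, and $\xi_{n-1}$ is the projection of $\xi_0$ on the $s^*$-panel of $\xi_n$. Since $D_s$ is null, $\delta(g\xi_0,\xi_0)\geq s$ in the Bruhat order. By \eqref{demazure}, $\delta(g\xi_0,\xi_{n-1})\geq s*(sw_0)=w_0$. So $\xi_{n-1}$ is opposite $g\xi_0$, and is not its projection on that panel. We conclude by Lemma \ref{gallery}.
\end{proof}

\section{Equidistribution along a wall}

In this section we fix $s\in S$ and $\lambda\in L$ in the relative interior of $Q\cap sQ$. We let $\tau\phi(x)=\phi(x-\lambda)$.

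\subsection{Ergodicity}

For cocompact lattices in dimension $2$, the following statement is in \cite{LW}, which extends \cite{BCL}.

\begin{proposition}\label{ergodic}
The transformation $\tau$ of $\Gamma\backslash\scrF$ is ergodic.
\end{proposition}

\begin{proof}
Let $u$ be a bounded function invariant under $\Gamma$ and $\tau$. Approximate it in $L^2(\Gamma\backslash\scrF)$ by functions which depend on the restriction of $\phi$ to a finite set, and apply powers of $\tau$. We find that $u$ is measurable with respect to the restriction of $\phi$ to any half-apartment whose wall is not parallel to $\lambda$.

Choose $t\in S$ not commuting with $s$. As $tst\notin S$, no wall of the sector $Q'=tQ$ is parallel to $\lambda$. An embedding $\phi$ is determined by $\xi=\phi(Q')$ and by the class $\tilde\zeta$ of $\phi|_{-Q'}$ modulo agreement on a subsector. The space of such classes is $\Delta\times L$, and in these coordinates $m$ is equivalent to a product measure.

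Let $\alpha$ be a root which is positive on $Q'$ and vanishes on one of its walls. Suppose that two embeddings have the same $\tilde\zeta$, and that their chambers $\xi$ share the panel corresponding to $\alpha$. Their apartments then share a root at infinity, so they agree on $\{\alpha\leq-n\}$ for some $n$. By the first paragraph, $u$ has a version which takes the same value on any two such embeddings. Hence, for almost every $\tilde\zeta$, the function $u(\cdot,\tilde\zeta)$ is fixed by all the operators $E_{s'}$. By Lemma \ref{gallery}, $u$ depends only on $\phi|_{-Q'}$. Symmetrically, it depends only on $\phi|_{Q'}$.

In a thick spherical building any two chambers have a common opposite. So (M1) shows that $u=u_0(\phi(0))$ for some function $u_0$ on vertices of type $0$. The same argument applies to the translates of $u$, so $u_0(\phi(\mu))$ depends only on $\phi(0)$, for every $\mu\in L$. Now let $y,y'$ be the vertices of type $0$ of two alcoves which share the opposite panel. Taking for $\phi(0)$ the vertex of type $0$ of a third alcove on this panel, we get $u_0(y)=u_0(y')$. Hence $u_0$ is constant.
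\end{proof}

Call $\phi\in\scrF$ \emph{generic} if the measures $\frac1N\sum_{k=1}^N\sum_{a\in\Gamma}\delta_{a\tau^k\phi}$ converge to $m/v$ on every cylinder. They then converge on all continuous functions with compact support. Almost every $\phi$ is generic by Birkhoff's theorem, but we need more.

\begin{lemma}\label{generic}
For almost every $\zeta\in\Delta$, every $\phi$ such that $\phi(-Q)$ belongs to the $s^*$-panel of $\zeta$ is generic.
\end{lemma}

\begin{proof}
For a cylinder defined on a finite convex set $Y\supset-c_0$, the convergence depends only on the restriction of $\phi$ to $\Conv(Y-\RR_+\lambda)$. By (M3), the rays $\phi|_{-\RR_+\lambda}$ having an extension for which it fails form a null set. Such a ray is determined by $\phi(0)$ and by the $s^*$-panel of $\phi(-Q)$. There are only countably many vertices and cylinders.
\end{proof}

\subsection{Pairs of chambers}

\begin{proposition}\label{equi}
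There are probability measures $\alpha_N$ on $\Gamma$ with the following properties, where $\EE_N$ denotes the expectation for $(a,\xi)$ of law $\alpha_N\times\nu$.
\begin{enumerate}
\item For $\gamma\in\Gamma$ and $\psi\in L^\infty(\Delta)$, we have $\EE_N\,\psi(a\gamma\xi)\to\int\psi\,d\nu'$.
\item For $\gamma_1\neq\gamma_2$ and $\varepsilon>0$ there is $C_0$ such that, for every finite family of disjoint Borel sets $D_j\subset\Delta$ and Borel functions $\psi_j\colon\Delta\to[0,1]$,
\[
\limsup_N\EE_N\sum_j1_{D_j}(a\gamma_1\xi)\,\psi_j(a\gamma_2\xi)\leq\varepsilon+C_0\sum_j\int_{D_j}E_s\psi_j\,d\nu .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\zeta$ with law $\nu$, independently of $\xi$. Let $P$ be its $s^*$-panel, and let $x_k=\phi_{o,\zeta}(-kw_0\lambda)$. These vertices depend only on $P$. Choose $k$ uniformly in $\{1,\dots,N\}$, and then $a\in\Gamma$ with probability $\chi(ax_k)$. We let $\alpha_N$ be the law of $a$.

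We will use the convex cone $U=-(Q\cup sQ)$, which contains $-\lambda$ in its interior. The convex hull of a subsector of $-Q$ and a subsector of $-sQ$ contains $U-k\lambda$ for large $k$. So if an embedding of $U$ sends $-Q$ and $-sQ$ to two chambers at infinity of some apartment, then it sends $U-k\lambda$ into this apartment for large $k$.

(1) By Birkhoff's theorem and Proposition \ref{ergodic}, the $\tau$-averages of the function
\[
\phi\mapsto\sum_a\chi(a\phi(0))\,\psi(a\phi(Q))
\]
converge almost everywhere to $\int\psi\,d\nu'$. Hence for almost every $(\xi,\zeta')$ they converge at all $\phi$ with $\phi(Q)=\gamma\xi$ and $\phi(-Q)=\zeta'$. By (M2), for almost every $(\xi,\zeta)$ we can find such a chamber $\zeta'$ in $P$, opposite $\gamma\xi$, whose germ at $o$ differs from that of $\zeta''=\proj_P(\gamma\xi)$.

The sectors from $o$ to $\zeta'$ and $\zeta''$ then form an embedding of $U$, which sends $-k\lambda$ to $x_k$. The apartment through $\gamma\xi$ and $\zeta'$ contains $\zeta''$. So it has a parametrization $\phi$ with $\phi(Q)=\gamma\xi$, $\phi(-Q)=\zeta'$ and $\phi(-k\lambda)=x_k$ for all large $k$. The averages at this $\phi$ are asymptotic to the expectation of $\psi(a\gamma\xi)$ given $(\xi,\zeta)$. Dominated convergence gives (1).

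This $\phi$ is almost surely generic, by Lemma \ref{generic}. Therefore the law of $ax_k$ converges to the law of $\phi(0)$ under $\hat m$. In particular there is a finite set $O$ of vertices such that $ax_k\in O$ with probability at least $1-\varepsilon/2$, for all large $N$.

(2) Put $\xi_i=\gamma_i\xi$ and $\zeta_i=\proj_P\xi_i$. Almost surely $\zeta_i$ is the only chamber of $P$ not opposite $\xi_i$, and $\zeta_1\neq\zeta_2$ by Lemma \ref{separate}. Choose $\phi_1$ with $\phi_1(Q)=\xi_1$ and $\phi_1(-Q)=\zeta_2$. Then $\phi_1(-sQ)=\zeta_1$, and $\phi_1$ is almost surely generic.

The apartment through $\xi_2$ and $\zeta_1$ contains $\zeta_2$. It therefore has a parametrization $\phi_2$ which agrees with $\phi_1$ on a translate of $U$, and then $\phi_2(sQ)=\xi_2$. Note that $\tau^k\phi_1$ and $\tau^k\phi_2$ agree on balls around the origin whose radii tend to infinity.

The vertices $x_k$ and $\phi_1(-k\lambda)$ move along asymptotic rays. So there is $R$ such that, outside a set of pairs $(\xi,\zeta)$ of measure $\varepsilon/2$, we can choose $\phi_1$ so that they stay within distance $R$. Let $O'$ be the finite set of vertices of type $0$ within distance $R$ of $O$. Let $F\colon\Delta^2\to[0,1]$ be continuous. For the pairs $(\xi,\zeta)$ just described, the contribution of the event $ax_k\in O$ to the conditional expectation of $F(a\xi_1,a\xi_2)$ is at most
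\[
\frac1N\sum_{k=1}^N\sum_{a\in\Gamma}1_{O'}\big(a\tau^k\phi_1(0)\big)\,F\big(a\tau^k\phi_1(Q),\,a\tau^k\phi_2(sQ)\big).
\]
The inner sum has a bounded number of non-zero terms. By uniform continuity we may replace $\phi_2$ by $\phi_1$ in the limit. By genericity and Fatou's lemma,
\[
\limsup_N\EE_NF(a\xi_1,a\xi_2)\leq\varepsilon+\frac1v\int_{\phi(0)\in O'}F(\phi(Q),\phi(sQ))\,dm .
\]
By (M2) and the boundedness of the densities $d\nu_x/d\nu$ and their inverses, the last term is at most $C_0$ times the integral of $F$ for the measure $d\nu(\xi)\,E_s(\xi,d\xi')$.

This proves (2) for clopen sets $D_j$ and continuous functions $\psi_j$. The general case follows by approximation in $L^1(\nu+\nu')$, the error on the left-hand side being controlled by (1).
\end{proof}

\section{Property (T) for modules}

The goal of this section is the following.

\begin{theorem}\label{linearT}
A $\CC\Gamma$-module with almost invariant filtrations has a non-zero finite-dimensional submodule.
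\end{theorem}

Fix three types of vertices of $X$. They span a Euclidean triangle in each alcove. Let $\theta_i$ be its angle at the vertex of type $i$. In this section, $i,j,k$ always denote these three types in some order.

\subsection{Angles in links}

The next estimate is of the kind proved in \cite{Kassabov,Oppenheim}.

\begin{lemma}\label{angle}
We have $\cos\theta_i\geq0$, and there is $\kappa<1$ with the following property. Let $x$ be a vertex of type $i$, and let $\EE$ be the average over the alcoves containing $x$. Let $y_j,y_k$ be functions on these alcoves, with values in a real Hilbert space, which depend only on the vertex of type $j$ and $k$ respectively. Then
\[
\EE\langle y_j,y_k\rangle\leq\langle\EE y_j,\EE y_k\rangle+\kappa\cos\theta_i\,\big(\EE\|y_j\|^2\big)^{1/2}\big(\EE\|y_k\|^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $J$ be the set of all types other than $i$. For $s\in J$ let $P_s$ be the average over $s$-panels, and $Q_s=1-P_s$. Put $c_{st}=\cos(\pi/m_{st})$ for $s\neq t$, where $m_{st}\in\{2,3,4,6\}$ is the Coxeter exponent.

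A residue of type $\{s,t\}$ is a generalized $m_{st}$-gon of some order $(q,q')$, with $q,q'\geq2$. By \cite{FH}, the square of the cosine of the angle between the images of $P_s$ and $P_t$, modulo their intersection, is respectively
\[
0,\qquad\frac q{(q+1)^2},\qquad\frac{q+q'}{(q+1)(q'+1)},\qquad\frac{q+q'+\sqrt{qq'}}{(q+1)(q'+1)} .
\]
The last three numbers are smaller than $1/4$, $1/2$ and $3/4$. So this cosine is at most $\kappa c_{st}$ for some $\kappa<1$. On the orthogonal complement of $\ker P_s\cap\ker P_t$, the norm of $Q_tQ_s$ equals this cosine. Since $Q_tP_s=Q_t-Q_tQ_s$ vanishes on $\ker P_s\cap\ker P_t$, we get
\[
\|Q_tP_sy\|\leq\|Q_ty\|+\kappa c_{st}\|Q_sy\| .
\]

The matrix on $J$ with diagonal entries $1$ and other entries $-c_{st}$ is the Gram matrix of the normals to the walls of an alcove at $x$. Its inverse $G$ has non-negative entries and is the Gram matrix of vectors along the edges at $x$. Thus $\cos\theta_i=G_{jk}/\sqrt{G_{jj}G_{kk}}$.

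Put $\ell(y)=\sum_sG_{sk}\|Q_sy\|$. For $s\neq k$ we have $G_{sk}=\sum_{t\neq s}c_{st}G_{tk}$, hence
\[
\ell(P_sy)\leq\ell(y)-(1-\kappa)G_{sk}\|Q_sy\| .
\]
Let $y$ be a real function of the vertex of type $j$, so that $Q_sy=0$ for $s\neq j$. Apply $P_j$, and then all the $P_s$ with $s\neq k$, cyclically. The result converges to the conditional expectation $y'$ of $y$ given the vertex of type $k$. Therefore $G_{kk}\|Q_ky'\|\leq\kappa G_{jk}\|Q_jy\|$.

Exchange $j$ and $k$, and let $y''$ be the conditional expectation of $y'$ given the vertex of type $j$. We obtain $\|Q_jy''\|\leq\kappa^2\cos^2\theta_i\,\|Q_jy\|$. As $Q_jy\neq0$ when $y$ is not constant, every eigenvalue of $y\mapsto y''$ on functions of mean zero is at most $\kappa^2\cos^2\theta_i$. The lemma follows.
\end{proof}

\subsection{Shrinking a triangle}

\begin{proof}[Proof of Theorem \ref{linearT}]
Give each $\Gamma$-orbit of alcoves $c$ a mass proportional to $1/|\Gamma_c|$, with total mass $1$. We use the corresponding $L^2$-distance $d$ on square-integrable equivariant maps from alcoves to $\calC(M)$. A \emph{triangle} is a triple $(F_i,F_j,F_k)$ of such maps, where each map depends only on the vertex of the indicated type. Its sides are $D_{ij}=d(F_i,F_j)$, and its energy is $\mathcal E=D_{ij}^2+D_{jk}^2+D_{ik}^2$.

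For a vertex $x$ of type $i$, let $\mu_x$ be the average of $\frac12(\delta_{F_j(c)}+\delta_{F_k(c)})$ over the alcoves $c\ni x$. Replace $F_i$ by $F_i'(x)=b(\mu_x)$. By \eqref{variance}, the energy drops by at least $2d(F_i,F_i')^2$. We claim that the new triangle satisfies
\begin{equation}\label{cosines}
D_{jk}^2\geq D_{ij}^2+D_{ik}^2-2\kappa\cos\theta_i\,D_{ij}D_{ik}.
\end{equation}

Fix $x$, write $b=b(\mu_x)$, and take inner products $h$ as in Proposition \ref{bar}, with error tending to $0$. On the alcoves containing $x$, put $y_j=F_j^h-b^h$ and $y_k=F_k^h-b^h$. Then $\EE y_j+\EE y_k\to0$. Also $\int\tr(f^hb^h)\,d\mu_x\to\|b\|^2=\int\langle f,b\rangle\,d\mu_x$, so
\[
\EE\|y_j\|_2^2+\EE\|y_k\|_2^2\longrightarrow\EE\,d(F_j,b)^2+\EE\,d(F_k,b)^2 .
\]
By \eqref{maxh} we have $\|y_j\|_2\leq d(F_j,b)$, $\|y_k\|_2\leq d(F_k,b)$ and $\|y_j-y_k\|_2\leq d(F_j,F_k)$. Lemma \ref{angle} now gives \eqref{cosines} for the averages at $x$. Integrating over $x$ and using the Cauchy--Schwarz inequality proves the claim.

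Call \emph{round} the three successive replacements, one for each type. There is $\beta<1$ such that a round multiplies the energy by at most $\beta$. Otherwise, take triangles of energy $1$ for which the drop tends to $0$. Their sides subconverge to three numbers, not all zero, which satisfy the triangle inequalities and all three inequalities \eqref{cosines}. None of them is zero, since $D_{jk}=0$ would give $D_{ij}=D_{ik}>0$, against \eqref{cosines}. So they are the sides of a Euclidean triangle, possibly flat. Its angle at $i$ is at least $\theta_i$, and strictly larger if $\theta_i$ is acute. This is absurd, as the $\theta_i$ add up to $\pi$.

Repeating rounds, we thus get Cauchy sequences of maps, whose energy tends to $0$ and whose total displacement is $O(\sqrt{\mathcal E})$.

Let $f_n$ be almost invariant filtrations, and put $F^n(x)=b(\sum_a\chi(ax)\delta_{a^{-1}f_n})$. This map is equivariant and bounded by $1$, and $d(F^n(x),f_n)\to0$ for each $x$, by \eqref{variance}. By dominated convergence, the resulting triangles have energy tending to $0$, and their vertices have norm tending to $1$. Start the iteration from one of them, with $n$ large. Then at some vertex $x$ the values form a Cauchy sequence whose norm does not tend to $0$. Since the energy tends to $0$ and $x$ is joined to $\gamma x$ by a gallery, this sequence satisfies the assumptions of Lemma \ref{cauchy}.
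\end{proof}

\begin{corollary}\label{fg}
Every lattice of $X$ is finitely generated.
\end{corollary}

\begin{proof}
We may assume that it preserves types. Write it as an increasing union of finitely generated subgroups $\Gamma_n$. The module $\bigoplus\CC[\Gamma/\Gamma_n]$ has almost invariant lines. So it has a non-zero finite-dimensional submodule, and some $\Gamma_n$ has finite index.
\end{proof}

\section{Modules satisfying a relation}

For a non-zero vector $e$ of a $\CC\Gamma$-module $M$ and a finite set $T\subset\Gamma$, put
\[
\rk(T)=\max_{\sigma\in\Gamma}\dim\Span\{\gamma\sigma e\mid\gamma\in T\}.
\]
Note that $\rk(aT)=\rk(T)$ for every $a\in\Gamma$.

\subsection{Amenability}\label{sec:amenable}

\begin{theorem}\label{amenable}
If $\inf_T\rk(T)/|T|=0$, then $M$ has almost invariant filtrations.
\end{theorem}

We start from the amenability of the action on $\Delta$ (see \cite{Lecureux}), in the following explicit form. Let $L_n\subset L\cap Q$ be F\o lner sets for $L$ whose distance to the boundary of $Q$ tends to infinity. Define probability measures on $\Gamma$ by
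\[
\pi_n^\xi(\sigma)=\frac1{|L_n|}\sum_{x\in L_n}\chi\big(\sigma^{-1}\phi_{o,\xi}(x)\big).
\]
For fixed $n$ they are supported in a common finite set. On a subsector, $\gamma\phi_{o,\xi}$ and $\phi_{o,\gamma\xi}$ differ by a translation in $L$. Hence
\begin{equation}\label{reiter}
\|\gamma\pi_n^\xi-\pi_n^{\gamma\xi}\|_1\to0\qquad\text{for all $\gamma$ and $\xi$.}
\end{equation}

Let $\mu_n$ be the law of the line $\CC\sigma e$, where $\xi$ has law $\nu$ and $\sigma$ has law $\pi_n^\xi$. Put $f_n=\sqrt{b(\mu_n)}$ and $\rho(\gamma)=\lim_\omega\langle\gamma f_n,f_n\rangle$. Let $\mathcal H_n$ be the Hilbert space given by Lemma \ref{lines} for $\mu_n$, and let $u_n(\sigma)\in\mathcal H_n$ be the unit vector attached to $\sigma e$. To a sequence $Z=(Z_n)$ of orthogonal projections of the spaces $\mathcal H_n$ we associate the function
\[
\psi_Z=\lim_\omega\Big(\xi\mapsto\int\|Z_nu_n(\sigma)\|^2d\pi_n^\xi(\sigma)\Big),
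\]
where the limit is taken in the weak-$*$ topology of $L^\infty(\Delta)$. It has values in $[0,1]$.

Given $\gamma\in\Gamma$ and an integer $K\geq1$, apply Lemma \ref{lines} with $\mu'=\gamma\mu_n$. Using \eqref{reiter}, we obtain a sequence $Z$ whose function $\psi=\psi_{\gamma,K}$ satisfies
\begin{equation}\label{psi}
\int\psi\,d\nu\leq\frac1K,\qquad\int\psi(\gamma\xi)\,d\nu(\xi)\geq1-\sqrt K\,\rho(\gamma).
\end{equation}
Let $\Psi$ be the countable set of all the functions $\psi_{\gamma,K}$. If $E$ is a Markov operator preserving $\nu$, we say that $E$ \emph{dominates} $\Psi$ if the function
\[
\eta_C=\sup_{\psi\in\Psi}(\psi-CE\psi)_+
\]
decreases to $0$ almost everywhere as $C\to\infty$. The relation enters the proof only through the next statement.

\begin{proposition}\label{dominate}
Under the assumption of Theorem \ref{amenable}, every $E_s$ dominates $\Psi$.
\end{proposition}

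\begin{proof}
Otherwise there is $c>0$ with $\int\eta_C\,d\nu'>c$ for all $C$. Fix a finite set $T\subset\Gamma$ and $\varepsilon>0$. Let $C_0$ be given by Proposition \ref{equi} for all pairs of distinct elements of $T$, and take $C=C_0/\varepsilon$. There are finitely many functions $\psi_j=\psi_{Z^j}\in\Psi$ and disjoint Borel sets $D_j$ such that
\[
\psi_j>CE_s\psi_j\ \text{ on }D_j,\qquad\sum_j\int_{D_j}\psi_j\,d\nu'>c .
\]
In particular $C_0\sum_j\int_{D_j}E_s\psi_j\,d\nu\leq\varepsilon$.

Choose $(a,\xi)$ with law $\alpha_N\times\nu$, and then $\sigma$ with law $\pi_n^\xi$. For $\gamma\in T$, let $Z(\gamma)=Z^j_n$ if $a\gamma\xi\in D_j$, and $Z(\gamma)=0$ if there is no such $j$. Consider the random matrix
\[
A_{\gamma\gamma'}=\big\langle Z(\gamma)u_n(a\gamma\sigma),\,u_n(a\gamma'\sigma)\big\rangle\qquad(\gamma,\gamma'\in T).
\]
By Lemma \ref{lines}(1) its rank is at most $\rk(T)$. Hence $(\tr A)^2\leq\rk(T)\|A\|_2^2$, and so
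\begin{equation}\label{trace}
(\EE\tr A)^2\leq\rk(T)\,\EE\|A\|_2^2 .
\end{equation}

We have $|A_{\gamma\gamma'}|^2\leq\|Z(\gamma)u_n(a\gamma'\sigma)\|^2$ and $A_{\gamma\gamma}=\|Z(\gamma)u_n(a\gamma\sigma)\|^2\leq1$. By \eqref{reiter} and the quasi-invariance of $\nu$, for fixed $N$,
\[
\lim_{n\to\omega}\EE\,\|Z(\gamma)u_n(a\gamma'\sigma)\|^2=\EE_N\sum_j1_{D_j}(a\gamma\xi)\,\psi_j(a\gamma'\xi).
\]
Now let $N\to\infty$ and apply Proposition \ref{equi}. If $\gamma=\gamma'$, the right-hand side has a limit larger than $c$. If $\gamma\neq\gamma'$, its upper limit is at most $2\varepsilon$. Thus \eqref{trace} gives
\[
c^2|T|^2\leq\rk(T)\big(|T|+2\varepsilon|T|^2\big).
\]
Since $\varepsilon$ is arbitrary, $\rk(T)\geq c^2|T|$ for every $T$, which contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amenable}]
If $E$ and $E'$ dominate $\Psi$, then so does $EE'$. Indeed, for $\psi\in\Psi$,
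\[
\psi\leq CC'\,EE'\psi+CE\eta'_{C'}+\eta_C ,
\]
and the error is small in $L^1$ if we choose first $C$ and then $C'$ large. So $\Psi$ is dominated by the product $E$ of the $E_s$ along a reduced word for $w_0$. By Lemma \ref{gallery}, $E$ has a kernel $\kappa(\xi,\zeta)\,d\nu(\zeta)$, and
\[
E\psi(\xi)\leq C'\int\psi\,d\nu+\int(\kappa(\xi,\zeta)-C')_+\,d\nu(\zeta).
\]
The last term decreases to $0$ almost everywhere as $C'\to\infty$. Therefore there are an integer $C\geq1$ and a function $\eta\colon\Delta\to[0,1]$ such that
\[
\int\eta\,d\nu'\leq\frac14,\qqu\psi\leq C\int\psi\,d\nu+\eta\quad\text{for all }\psi\in\Psi .
\]
Take $K=4C$. By \eqref{psi}, for every $\gamma\in\Gamma$,
\[
\sqrt K\,\rho(\gamma)\geq\frac34-\int\eta(\gamma\xi)\,d\nu(\xi).
\]
Let $p$ be a finitely supported probability measure on $\Gamma$. By Proposition \ref{equi}(1) there is $a\in\Gamma$ such that $\sum_\gamma p(\gamma)\int\eta(a\gamma\xi)\,d\nu(\xi)\leq1/2$. Then $\sum_\gamma p(\gamma)\rho(a\gamma)\geq1/(4\sqrt K)$, and Lemma \ref{average} applies.
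\end{proof}

\subsection{Conclusion}

We now let $\Gamma$ be any lattice of $X$, and $\Gamma_0$ its type-preserving subgroup, which has finite index.

\begin{lemma}\label{amplify}
If $\rk(T)<|T|$ for some finite $T\subset\Gamma$, then $\inf_{T\subset\Gamma_0}\rk(T)/|T|=0$.
\end{lemma}

\begin{proof}
We first check that non-trivial conjugacy classes of $\Gamma$ are infinite. Suppose that $g\in\Gamma$ commutes with a finite-index subgroup $\Gamma'$ of $\Gamma_0$. The distance from $\phi(0)$ to $g\phi(0)$ is then a function on $\Gamma'\backslash\scrF$. Let $\mu\in L$ be interior to $Q$. By Poincar\'e recurrence, for almost every $\phi$ the displacement of $g$ at $\phi(n\mu)$ is bounded along a subsequence. So $g$ fixes the end of this ray, and hence the chamber $\phi(Q)$. By density it fixes all of $\Delta$, and $g=1$.

For finite sets $T_1,T_2$ and $g\in\Gamma$, we have $\rk(T_1gT_2)\leq\rk(T_1)\rk(T_2)$, because the span of $T_2\sigma e$ has a basis contained in $\Gamma e$. On the other hand, $|T_1gT_2|=|T_1||T_2|$ unless $g$ lies in one of finitely many cosets of centralizers of non-trivial elements. These centralizers have infinite index, so by Neumann's lemma the cosets do not cover $\Gamma$. Iterating, we find sets $T$ with $\rk(T)/|T|$ arbitrarily small. Finally, replace $T$ by the largest of the sets $aT\cap\Gamma_0$, $a\in\Gamma$.
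\end{proof}

\begin{proof}[Proof of Theorems \ref{onesided} and \ref{main}]
Suppose that for every $\sigma\in\Gamma$ there is a non-zero $r_\sigma\in k\Gamma$, supported in $T$, with $r_\sigma\sigma e=0$. The coefficients of the $r_\sigma$ generate a countable field $k_0$, which we embed in $\CC$. Let $M_1$ be the quotient of $k_0\Gamma$ by the left ideal generated by the $r_\sigma\sigma$. It is infinite-dimensional, since $k\otimes_{k_0}M_1$ maps onto $k\Gamma e$. Passing to $M=\CC\otimes_{k_0}M_1$, with $e$ the class of $1$, we may assume that $k=\CC$.

Let $M_0$ be the sum of the finite-dimensional submodules of $M$. Then $e\notin M_0$. We claim that $M/M_0$ has no non-zero finite-dimensional submodule. Indeed, lift such a submodule to a finite-dimensional subspace $V$. By Corollary \ref{fg} there is a finite-dimensional submodule $V_0$ such that a finite symmetric generating set maps $V$ into $V+V_0$. Then $V+V_0$ is a submodule, so $V\subset M_0$. As $\Gamma_0$ has finite index, $M/M_0$ has no non-zero finite-dimensional $\Gamma_0$-submodule either.

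The image of $e$ in $M/M_0$ still satisfies $\rk(T)<|T|$. By Lemma \ref{amplify} and Theorem \ref{amenable}, the $\Gamma_0$-module $M/M_0$ has almost invariant filtrations. This contradicts Theorem \ref{linearT}. Theorem \ref{onesided} is proved, and Theorem \ref{main} follows as explained in the introduction.
\end{proof}

\subsection{Positive characteristic}

\begin{example}\label{charp}
Let $k$ have characteristic $p>0$, and let $\Gamma$ be a cocompact lattice in $\mathrm{PGL}_3(\mathbf F_p(\!(t)\!))$. Let $A$ be the $\mathbf F_p$-span of $\Gamma$ in the adjoint representation. It is infinite, hence infinite-dimensional over $\mathbf F_p$. The entries of a word of length $n$ are polynomials of degree at most $n$ in the entries of the generators. So the ball of radius $n$ spans a subspace of $A$ whose dimension is polynomially bounded, whereas $\Gamma$ has exponential growth. Therefore the kernel of $k\Gamma\to k\otimes A$ is a non-zero ideal of infinite codimension.
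\end{example}

\begin{theorem}\label{uniform}
Let $\Gamma$ be a lattice of $X$ and let $T\subset\Gamma$ be finite. There is an integer $n$ with the following property. If $k$ has characteristic zero or larger than $n$, then every ideal of $k\Gamma$ containing a non-zero element supported in $T$ has codimension at most $n$.
\end{theorem}

\begin{proof}
Otherwise, choose for each $n$ a field $k_n$ and an element $r_n\in k_n\Gamma$ generating an ideal which violates the statement. The ultraproduct $k$ of the $k_n$ has characteristic zero, and the $r_n$ define a non-zero element $r\in k\Gamma$. Let $B_R$ be the ball of radius $R$ in $\Gamma$. By Theorem \ref{main} there is $R$ with $B_{R+1}\subset\Span B_R+(r)$. This inclusion is witnessed by finitely many identities involving finitely many scalars, so it holds for $r_n$, for $\omega$-almost all $n$. For these $n$ the ideal $(r_n)$ has codimension at most $|B_R|$, a contradiction.
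\end{proof}

\end{document}
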